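\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{corE}{Corollary E}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
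\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[On absolute profinite rigidity of Kleinian groups]{On absolute profinite rigidity of Kleinian groups: the congruence case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every congruence arithmetic lattice in $\PSL_2(\C)$ is determined by its finite quotients amongst all finitely generated residually finite groups. This covers all Bianchi groups, all maximal arithmetic lattices, and the figure-eight knot group. The main step applies to any fibred hyperbolic $3$-manifold group $\Gamma$. We show that if a finitely generated group $\Delta$ has the same profinite completion as $\Gamma$, then each complex character of $\Gamma$ yields a character of $\Delta$, continuously and Galois equivariantly. To do so we recover the traces of individual periodic orbits from twisted Lefschetz numbers.
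\end{abstract}

\maketitle

\section{Introduction}

A finitely generated residually finite group $\Gamma$ is \emph{profinitely rigid} if every finitely generated residually finite group $\Delta$ with $\widehat\Delta\cong\widehat\Gamma$ is isomorphic to $\Gamma$. One also speaks of \emph{absolute} rigidity, to stress that nothing further is assumed about $\Delta$. Bridson and Reid have conjectured that all lattices in $\PSL_2(\C)$ have this property; see \cite[Question~4.3]{Reid} and the introduction of \cite{Xu}.

The first examples were found by Bridson--McReynolds--Reid--Spitler \cite{BMRS}. They include the Bianchi group $\PSL_2(\Z[e^{2\pi i/3}])$ and the fundamental group of the Weeks manifold, and more were added by Bridson--Reid \cite{BR22} and Cheetham-West \cite{CW}. These proofs start from lattices with exceptionally few representations into $\PSL_2(\C)$, and they have produced a finite list of arithmetic examples.

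Much more is known when $\Delta$ is assumed to be a lattice too. Liu proved that only finitely many lattices share a profinite completion \cite{Liu}. Xu recently proved that two lattices in $\PSL_2(\C)$ with isomorphic profinite completions are isomorphic \cite{Xu}; see also the work of Hou \cite{Hou}. What remains of the conjecture is therefore to show that $\Delta$ is a lattice at all.

Our starting point is the method used by Liu, and carried over to free-by-cyclic groups by Hughes--Kudlinska \cite{HK}. Twisted Alexander polynomials of a mapping torus are visible in finite quotients, they determine twisted Lefschetz numbers, and conjugacy separability then tells the periodic orbits apart. In those papers both groups are mapping tori, and the method is used to count orbits. We observe that it needs the dynamics on one side only. After tensoring with an arbitrary linear representation of $\Delta$, it computes the trace of each periodic orbit of $\Gamma$ from the cohomology of $\Delta$.

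To state the result, let $K$ be a number field with exactly one complex place and let $B$ be a quaternion algebra over $K$ which is ramified at every real place. Write $\G$ for the adjoint algebraic group, so that $\G(K)=B^\times/K^\times\leq\PSL_2(\C)$, and $\Af$ for the finite ad\`eles of $K$. Each compact open subgroup $C\leq\G(\Af)$ defines a lattice
\[\Lambda(C)=\G(K)\cap C.\]
Up to conjugacy, the \emph{arithmetic} lattices are those commensurable with some $\Lambda(C)$, and they lie in $\G(K)$. We call a lattice \emph{congruence} if it contains some $\Lambda(C)$.

\begin{thmA}
Every congruence lattice in $\PSL_2(\C)$ is profinitely rigid.
\end{thmA}

The theorem does not settle the whole conjecture. Arithmeticity is used to obtain a discrete representation of $\Delta$, and the congruence hypothesis is used to show that this representation is faithful.

\subsection{Characters and arithmetic quotients}
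The next theorem needs neither hypothesis. A representation of a finitely generated group $\Gamma$ over $\Qbar_p$ is \emph{bounded} if its image is relatively compact. Such a representation $\rho$ extends to a continuous representation $\widehat\rho$ of $\widehat\Gamma$.

\begin{thmB}
Let $\Gamma$ be the fundamental group of an orientable finite volume hyperbolic $3$-manifold which fibres over the circle. Let $\Delta\leq\widehat\Gamma$ be a finitely generated subgroup whose inclusion induces an isomorphism $\widehat\Delta\cong\widehat\Gamma$.
\begin{enumerate}
\item For every $a\colon\Gamma\to\Z$, the extension $\widehat a\colon\widehat\Gamma\to\widehat\Z$ takes integer values on $\Delta$.
\item For every $\rho\colon\Gamma\to\GL_n(\C)$ there is a semisimple $\rho^\sharp\colon\Delta\to\GL_n(\C)$, unique up to conjugacy, such that
\[\iota(\tr\rho^\sharp(\delta))=\tr\widehat{\iota\rho}(\delta)\]
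for all $\delta\in\Delta$ and all field isomorphisms $\iota\colon\C\to\Qbar_p$ with $\iota\rho$ bounded.
\item We have $(\alpha\rho)^\sharp\cong\alpha(\rho^\sharp)$ for all $\alpha\in\Aut(\C)$, and for each $\delta\in\Delta$ the function $\rho\mapsto\tr\rho^\sharp(\delta)$ is continuous.
\end{enumerate}
\end{thmB}

When $\Delta$ is a hyperbolic $3$-manifold group, (1) is the regularity theorem of Liu \cite{Liu} and Hanany \cite{Hanany}. Moving representations from $\Gamma$ to $\Delta$ through $p$-adic fields is an idea of \cite{BMRS}. The new content of (2) is that the outcome does not depend on $p$ or on $\iota$.

\begin{thmC}
Let $\Gamma\leq\PSL_2(\C)$ be an arithmetic lattice. Every finitely generated residually finite group $\Delta$ with $\widehat\Delta\cong\widehat\Gamma$ surjects onto a lattice commensurable with $\Gamma$.
\end{thmC}

\subsection{Applications}
We write $\OO_d$ for the ring of integers of $\Q(\sqrt{-d})$.

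\begin{corD}
The following groups are profinitely rigid: the Bianchi groups $\PSL_2(\OO_d)$ and $\PGL_2(\OO_d)$ for all square-free $d\geq1$, all maximal arithmetic lattices in $\PSL_2(\C)$, and the figure-eight knot group.
\end{corD}

Bridson--Reid had distinguished the figure-eight knot group from other $3$-manifold groups \cite{BR20}.

\begin{corE}
Every arithmetic lattice in $\PSL_2(\C)$ has a descending chain of profinitely rigid normal subgroups of finite index with trivial intersection.
\end{corE}

\subsection{Some unanswered questions}
A positive answer to the first question would extend Theorem~A to all arithmetic lattices.

\begin{question}
Is the surjection constructed in Theorem~C always injective?
\end{question}

\begin{question}
In Theorem~B, let $\rho$ be a lift to $\SL_2(\C)$ of the holonomy of a non-arithmetic manifold. Must $\rho^\sharp$ have discrete image?
\end{question}

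\subsection{Structure of the paper}
In Section~\ref{sec:prelim} we recall the necessary Nielsen theory, and express the trace of a periodic orbit through twisted Lefschetz numbers.

In Section~\ref{sec:reg} we prove Theorem~B(1). We compare the cohomology jump loci of $\Gamma$ and $\Delta$ over finite fields, cut them down to finite sets, and apply Kummer theory.

In Section~\ref{sec:traces} we define twisted Lefschetz numbers for $\Delta$ and finish the proof of Theorem~B.

In Section~\ref{sec:arith} we prove Theorem~C. The real places of $K$ are not seen by the profinite completion directly, and we control them by bending.

Finally, in Section~\ref{sec:rigid} we prove Theorem~A and its corollaries.

\subsection{Notation}
The following notation is used throughout.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|l|}
\hline
Symbol & Meaning\\
\hline
$\Pi$ & The common profinite completion of $\Gamma$ and $\Delta$\\
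$\varphi$, $F$, $t$ & Primitive fibred class of $\Gamma$, its kernel, an element with $\varphi(t)=1$\\
$H$, $H'$ & First homology of $\Gamma$ and of $\Delta$, modulo torsion\\
$L_m(V)$ & The $m$th Lefschetz number twisted by $V$\\
$\tau$ & A representation $\Pi\to\GL_d(\Z)$ with finite image\\
$Z^1(G;V)$ & The space of $1$-cocycles\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

We regard $\Gamma$ and $\Delta$ as dense subgroups of $\Pi$. If $U\leq\Pi$ is open, then $U\cap\Gamma$ and $U\cap\Delta$ both have profinite completion $U$. Until the end of Section~\ref{sec:traces}, the groups $\Gamma$ and $\Delta$ are as in Theorem~B.

We use the following consequences of the work of Agol, Wise and Kahn--Markovic, all collected in \cite{AFW}. A finite volume hyperbolic $3$-manifold is virtually fibred. Its fundamental group is conjugacy separable, and is good, so that its profinite completion is torsion-free. If the manifold is closed, then some finite cover contains an embedded closed orientable quasi-Fuchsian surface, and the fundamental group of the cover retracts onto that of the surface.

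\subsection{Bounded representations}
Cassels' embedding theorem \cite{Cassels} says that a finitely generated field of characteristic zero embeds in $\Q_p$, for infinitely many $p$, in such a way that any given finite set of non-zero elements consists of units. This has the following consequence.

\begin{lemma}\label{cassels}
Given finitely many complex representations of finitely generated groups, and finitely many non-zero complex numbers, there is an isomorphism $\iota\colon\C\to\Qbar_p$ which makes all matrix entries of the representations integral and all the numbers units.
\end{lemma}

\begin{lemma}\label{H1}
Let $V$ be a continuous representation of $\Pi$ over a finite field or over a finite extension of $\Q_p$. The dimensions of $H^0(G;V)$, $Z^1(G;V)$ and $H^1(G;V)$ are the same for $G=\Gamma$ and $G=\Delta$.
\end{lemma}

\begin{proof}
Invariant vectors agree by density. Cocycles with values in a profinite module $M$ are homomorphisms to $M\rtimes\Pi$ lifting the inclusion into $\Pi$, so they extend uniquely to $\Pi$. In the $p$-adic case, finite generation implies that every cocycle takes values in an invariant lattice.
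\end{proof}

\subsection{Nielsen fixed point theory}
The group $\Gamma$ acts on the universal cover of the fibre, as the group of lifts of the powers of the pseudo-Anosov monodromy. We call $\gamma\in\Gamma$ \emph{periodic} if $\varphi(\gamma)>0$ and $\gamma$ fixes a non-singular interior point. For a finite-dimensional representation $V$ of $\Gamma$ in characteristic zero, put
\[L_m(V)=\sum_i(-1)^i\tr\big(t^m\mid H^i(F;V)\big).\]

\begin{thm}[{\cite{Jiang,JiangGuo}; see also \cite[Section~8]{Liu}}]\label{nielsen}
For each $m\geq1$ there are a finite set $\mathcal E_m$ of pairwise non-conjugate elements of $\varphi^{-1}(m)$, and non-zero integers $n(\gamma)$, such that for all $V$
\[L_m(V)=\sum_{\gamma\in\mathcal E_m}n(\gamma)\tr V(\gamma).\]
Every periodic element of $\varphi^{-1}(m)$ is conjugate to an element of $\mathcal E_m$.
\end{thm}

Here $\mathcal E_m$ represents the essential orbit classes. The last sentence holds because a non-singular interior fixed point has index $\pm1$ and is alone in its Nielsen class, and all points of one orbit have the same index.

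\begin{lemma}\label{dense}
The periodic elements are dense in $\Pi$. Consequently, the character of a complex representation of $\Gamma$ is determined by its values on periodic elements.
\end{lemma}

\begin{proof}
Let $N\trianglelefteq\Gamma$ have finite index, and consider a coset $\gamma N$. We may assume $\varphi(\gamma)>0$. Then $\gamma$ induces a pseudo-Anosov map on the cover of the fibre with group $F\cap N$. All large powers of this map have non-singular fixed points. So for large $k\equiv1\pmod{[\Gamma:N]}$, the set $(F\cap N)\gamma^k\subseteq\gamma N$ contains a periodic element. For the second statement, use Lemma~\ref{cassels} to make two given representations bounded.
\end{proof}

The separation argument below is that of \cite[Section~8]{Liu} and \cite[Section~6]{HK}. What we add is the extra tensor factor $V$.

\begin{prop}[Isolating an orbit]\label{isolate}
Let $\gamma\in\mathcal E_m$. There are finitely many $c_i\in\Q$ and representations $\tau_i\colon\Pi\to\GL_{d_i}(\Z)$ with finite image such that, for $\gamma'\in\mathcal E_m$, the number $n(\gamma')\sum_ic_i\tr\tau_i(\gamma')$ is $1$ if $\gamma'=\gamma$ and $0$ otherwise. Hence, for all $V$,
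\begin{equation}\label{eq:isolate}
\tr V(\gamma)=\sum_ic_iL_m(V\otimes\tau_i).
\end{equation}
\end{prop}

\begin{proof}
Choose a finite quotient $Q$ of $\Gamma$ in which the elements of $\mathcal E_m$ remain non-conjugate. Let $Q'$ be the image of $\Gamma$ in $Q\times\Z/m|Q|$, where the second coordinate is given by $\varphi$. If $\gamma'\in\mathcal E_m$ is conjugate to $\gamma^k$ in $Q'$, then $k\equiv1\pmod{|Q|}$, and so $\gamma'=\gamma$. The characters of the rational representations of $Q'$ span the functions whose value at an element depends only on the conjugacy class of the cyclic subgroup it generates \cite[Section~13.1]{Serre}. This gives $c_i$ and $\tau_i$, and \eqref{eq:isolate} follows from Theorem~\ref{nielsen}.
\end{proof}

\section{Regularity}\label{sec:reg}

The goal of this section is Theorem~B(1). The groups $H$ and $H'$ are free abelian of the same rank $r$, and have the same completion $\widehat H$. Let $T=\Hom(H,\C^\times)$, and write $x^w$ for the value of $x\in T$ at $w\in H$.

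\subsection{Visible sets}
For each prime $\ell$ we identify $\Hom(H,\Fl^\times)$ with $\Hom(H',\Fl^\times)$, since both are the group of continuous characters of $\widehat H$.

\begin{defn}
A set $X\subseteq T$ is \emph{visible} if there are constructible subsets $\mathcal X\subseteq\Hom(H,\Gm)$ and $\mathcal X'\subseteq\Hom(H',\Gm)$, defined over a ring $R$ of cyclotomic integers, such that $X=\mathcal X(\C)$, and $\mathcal X(\Fl)=\mathcal X'(\Fl)$ for all large $\ell$ and all homomorphisms $R\to\Fl$.
\end{defn}

Visible sets are closed under finite unions and intersections, inversion, and translation by torsion points. The next proof is modelled on the use of Kummer theory in the support problem \cite{CS}.

\begin{lemma}\label{kummer}
Let $x$ belong to a finite visible set, and let $w\in H$ be such that $x^w$ is not a root of unity. Then there is $a\colon H\to\Z$ with $a(w)\neq0$ and $\widehat a(H')\subseteq\Z$.
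\end{lemma}

\begin{proof}
As $\mathcal X(\C)$ is finite, so is $\mathcal X(\Fl)=\mathcal X'(\Fl)$ for large $\ell$, and hence so is $X'=\mathcal X'(\C)$. Thus $x$ and all $y\in X'$ take values in a finitely generated subgroup $A\leq E^\times$, for some number field $E\supseteq R$. For $y\in X'$ define
\[d_y\colon H'\to\widehat A,\qquad d_y(h)=\widehat x(h)\,y(h)^{-1},\]
where $\widehat x\colon\widehat H\to\widehat A$ extends $x$. For almost all primes $\mathfrak l$ of $E$, the points of $\mathcal X'$ over $\Fl$ are the reductions of the points of $X'$, and the reduction of $x$ is one of them. So reduction modulo $\mathfrak l$, extended continuously to $\widehat A$, kills the image of some $d_y$.

We claim that some $d_y$ has torsion image. Otherwise, pick an element $e_y$ of infinite order in the image of each $d_y$. A lattice is not a finite union of subgroups of smaller rank, so there is $\xi\colon A\to\Z$ with $\widehat\xi(e_y)\neq0$ for all $y$. By Kummer theory \cite{Ribet}, there is an integer $c\geq1$ such that, for every $n$, the image of the Kummer map
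\[\operatorname{Gal}\big(E(\mu_n,A^{1/n})/E(\mu_n)\big)\to\Hom(A,\mu_n)\]
contains all $c$th powers. Choose $n$ with $c\,\widehat\xi(e_y)\notin n\widehat\Z$ for all $y$. By Chebotarev's theorem there are infinitely many $\mathfrak l$ such that
\[u^{(N\mathfrak l-1)/n}\equiv\zeta^{c\xi(u)}\pmod{\mathfrak l}\qquad\text{for all }u\in A,\]
with $\zeta$ a primitive $n$th root of unity in the residue field. No $e_y$ is killed by reduction modulo such a prime. This contradiction proves the claim.

Now take any $\xi\colon A\to\Z$ with $\xi(x^w)\neq0$, and put $a=\xi\circ x$. If $d_y$ has torsion image, then $\widehat a$ agrees with $\xi\circ y$ on $H'$.
\end{proof}

\subsection{Visible hypersurfaces}
Let $\rho\colon\Gamma\to\SL_2(\C)$ have Zariski dense image, let $k\geq1$, let $\tau$ have finite image, and put $V=\Sym^k\rho\otimes\tau$. The commutator subgroup of $F\cap\ker\tau$ has Zariski dense image under $\rho$. So for every $x\in T$ the cohomology $H^*(F;V\otimes x)$ is concentrated in degree one, where it has dimension $d=|\chi(F)|\dim V$. Define
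\[P_V(x)=\det\big(1-t\mid H^1(F;V\otimes x)\big).\]
By the Wang sequence,
\begin{equation}\label{eq:jump}
P_V(x)=0\iff\dim Z^1(\Gamma;V\otimes x)>\dim V.
\end{equation}
Grade $\C[H]$ by $\varphi$. By Theorem~\ref{nielsen} and Newton's identities, $P_V$ is an element of $\C[H]$ supported in degrees $0,\dots,d$, with degree zero part $1$, and
\begin{equation}\label{eq:log}
\log P_V=\sum_{m\geq1}\frac1m\sum_{\gamma\in\mathcal E_m}n(\gamma)\tr V(\gamma)\,x^{[\gamma]}
\end{equation}
as formal series. In particular, the coefficients of $P_V$ are regular functions of $\rho$.

A subgroup of $\SL_2(\C)$ is Zariski dense if and only if it acts irreducibly on $\Sym^6\C^2$. Consider the subsets of $\Hom(\Gamma,\SL_2(\C))$ defined by the irreducibility of $\Sym^6\rho$ together with finitely many conditions of the form
\begin{equation}\label{eq:cond}
\dim Z^1(\Gamma;\rho\otimes\tau)>\dim(\rho\otimes\tau).
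\end{equation}
They are closed in the Zariski open set of dense representations, which is non-empty because the holonomy lifts to $\SL_2(\C)$. By noetherianity there is a minimal non-empty set $\mathcal Z$ of this form.

\begin{lemma}\label{finiteZ}
The set $\mathcal Z$ consists of finitely many conjugacy classes, each defined over $\Qbar$.
\end{lemma}

\begin{proof}
If there are infinitely many classes, then the character is non-constant on some irreducible component $Y$ of $\mathcal Z$. By Lemma~\ref{dense} and \eqref{eq:isolate}, some function $\rho\mapsto L_m(\rho\otimes\tau)$ is non-constant on $Y$. Hence the polynomial
\[p_\rho(z)=P_{\rho\otimes\tau}(z^\varphi),\]
which has constant term $1$ and bounded degree, varies with $\rho\in Y$. The set of all roots of these polynomials is constructible and infinite, so it is cofinite in $\C$. Only finitely many numbers are roots of all of them.

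Thus, for large $N$, each primitive $N$th root of unity is a root of $p_\rho$ for some, but not all, $\rho\in Y$. Let $\kappa$ be the representation of $\Pi$ on $\Z[e^{2\pi i/N}]$ given by $\varphi$ modulo $N$. By \eqref{eq:jump}, condition \eqref{eq:cond} for $\tau\otimes\kappa$ holds on a proper non-empty subset of $Y$. This contradicts minimality. Finally, $\mathcal Z$ is defined over $\Q$, so its finitely many classes are defined over $\Qbar$.
\end{proof}

For $k\geq 1$ and $\tau$ with finite image, put
\[X_{k,\tau}=\{x\in T : P_{\Sym^k\rho\otimes\tau}(x)=0\text{ for some }\rho\in\mathcal Z\}.\]
By Lemma~\ref{finiteZ} this is a hypersurface. It is also visible. Indeed, the conditions defining $\mathcal Z$ and the right-hand side of \eqref{eq:jump} are constructible over $\Z$ for any finitely generated group. By Lemma~\ref{H1} they select the same pairs $(\rho,x)$ over $\Fl$ for $\Gamma$ and for $\Delta$. Now project to the $x$-coordinate.

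Fix $\rho\in\mathcal Z$ with entries in a number field. Factor each $P_{\Sym^k\rho\otimes\tau}$ into irreducibles in $\Qbar[H]$, normalised so that the part of lowest degree is $1$. We call a factor \emph{cyclotomic} if its zero set is a torsion translate of a subtorus. Such a factor is $1-\zeta x^w$, with $\zeta$ a root of unity and $\varphi(w)>0$.

\begin{lemma}\label{span}
As $k$ and $\tau$ vary, the supports of the non-cyclotomic factors span $H\otimes\Q$.
\end{lemma}

\begin{proof}
Suppose that a non-zero $a\colon H\to\Z$ vanishes on all these supports. Let $\mathcal T$ be the finite set of traces of finite order matrices over the field of definition of $\rho$. Each coset of $\ker a$ in $\Gamma$ has Zariski dense image, so there is $\gamma\in\Gamma$ with $a(\gamma)\neq0$ and $\tr\rho(\gamma)\notin\mathcal T$. Both conditions persist near $\gamma$ in $\Pi$, as one sees at a prime where $\rho$ is bounded. By Lemma~\ref{dense} we may take $\gamma\in\mathcal E_m$ for some $m$. An eigenvalue of $\rho(\gamma)$ is then not a root of unity. By Kronecker's theorem it is greater than $1$ for some absolute value $|\cdot|$ on $\Qbar$, so $|\tr\Sym^k\rho(\gamma)|$ grows exponentially in $k$.

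In \eqref{eq:log}, only the cyclotomic factors contribute monomials outside $\ker a$. Their degrees add up to at most $d$. Therefore
\[\sum_{\gamma'\in\mathcal E_m,\ a(\gamma')\neq0}n(\gamma')\,\tr\Sym^k\rho(\gamma')\,\tr\tau(\gamma')\]
is a sum of at most $|\chi(F)|(k+1)\dim\tau$ roots of unity. Taking the linear combination given by Proposition~\ref{isolate}, we get $|\tr\Sym^k\rho(\gamma)|=O(k)$, a contradiction.
\end{proof}

\subsection{Isolated characters}
We use Laurent's theorem \cite{Laurent}: an irreducible subvariety of a complex algebraic torus in which torsion points are Zariski dense is a torsion translate of a subtorus.

\begin{lemma}\label{isolated}
For every non-zero $w\in H$, some finite visible set contains a point $x$ such that $x^w$ is not a root of unity.
\end{lemma}

\begin{proof}
Let $Q=\sum q_ux^u$ be a non-cyclotomic factor. The normal to $\{Q=0\}$ at a smooth point $x$, in logarithmic coordinates, is $\sum q_ux^u\,u\in H\otimes\C$. These normals span the same space as the support of $Q$. Indeed, if a linear form $b$ kills them all, then $Q$ divides $\sum b(u)q_ux^u$. The support of this polynomial lies in that of $Q$ and omits $0$, so it vanishes.

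By Lemma~\ref{span}, we can therefore choose irreducible hypersurfaces $W_1,\dots,W_r$, not necessarily distinct, and a smooth point on each, with linearly independent normals $\nu_1,\dots,\nu_r$. No $W_i$ is a torsion translate of a subtorus, and all lie in one visible hypersurface $X$. We may assume $X=X^{-1}$.

For $\zeta\in T^r$ put $X_\zeta=\bigcap_i\zeta_i^{-1}X$. The variety of pairs $(x,\zeta)$ with $x\in X_\zeta$ has dimension $r^2=\dim T^r$. So $X_\zeta$ is finite for $\zeta$ in a dense Zariski open set, and it is visible when $\zeta$ is torsion. Suppose that $x^w$ is a root of unity for all $x$ in all these finite visible sets.

Consider the irreducible variety
\[I=\{(x,\zeta): x\zeta_i\in W_i\text{ for all }i\}\cong T\times W_1\times\dots\times W_r.\]
It has dimension $r^2$, and it dominates $T^r$ because the $\nu_i$ are independent. Hence the closure of its image under $(x,\zeta)\mapsto(x^w,\zeta)$ is a hypersurface in $\C^\times\times T^r$ with dense torsion points. By Laurent's theorem, an identity $x^{Nw}\prod_i\zeta_i^{u_i}=1$ holds on $I$, with $u_i\in H$ and $N\neq0$. Substituting $\zeta_i=y_ix^{-1}$ with $y_i\in W_i$, we find that $Nw=\sum_iu_i$, that $y^{u_i}$ is a constant $c_i$ on $W_i$, and that $\prod_ic_i=1$.

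Each $u_i$ is a multiple of $\nu_i$, so the $u_i/N$ are the components of $w$ along the $\nu_i$. Say $u_1\neq0$. Repeat the argument with $W_1^{-1}$ in place of $W_1$. The normals are unchanged, so after passing to a common multiple of $N$ we obtain the same $u_i$, and the relation $c_1^{-1}\prod_{i>1}c_i=1$. Thus $c_1^2=1$, and $W_1$ is a torsion translate of a subtorus. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~B(1)]
The classes $a\in\Hom(H,\Z)$ with $\widehat a(H')\subseteq\Z$ form a subgroup. It has rank $r$ by Lemmas~\ref{kummer} and~\ref{isolated}. An element of $\widehat\Z$ with a non-zero multiple in $\Z$ lies in $\Z$, so this subgroup is all of $\Hom(H,\Z)$.
\end{proof}

\section{Profinite invariance of traces}\label{sec:traces}

By Theorem~B(1) and density, $\widehat\varphi$ restricts to an epimorphism $\Delta\to\Z$, which we also call $\varphi$. We know nothing about the finiteness properties of its kernel. So we first rewrite $L_m$ using only $H^0$ and $H^1$ of the whole group.

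\subsection{Twisted Lefschetz numbers}
Let $G$ be $\Gamma$ or $\Delta$, and let $V$ be a representation of $G$ over a field $k$ which is $\C$ or $\Qbar_p$. For $z\in k^\times$ and $j\geq1$, let $V_{z,j}=V\otimes k[u]/(u-z)^j$, where $g$ acts on the second factor as $u^{\varphi(g)}$. Define
\begin{align*}
e_i^G(V,z)&=\limsup_{j\to\infty}\dim H^i(G;V_{z,j})\qquad(i=0,1),\\
\nu^G(V,z)&=2e_0^G(V,z)-e_1^G(V,z)+\epsilon\,e_0^G(V^*,z^{-1}),
\end{align*}
where $\epsilon=1$ if the fibre is closed and $\epsilon=0$ otherwise.

Suppose $G=\Gamma$, and let $g_i(z)$ be the algebraic multiplicity of $z^{-1}$ as an eigenvalue of $t$ on $H^i(F;V)$. The Wang sequence gives $e_0^\Gamma=g_0$ and $e_1^\Gamma=g_0+g_1$. Poincar\'e duality on the fibre gives $g_2(z)=\epsilon\,e_0^\Gamma(V^*,z^{-1})$. Hence $\nu^\Gamma=g_0-g_1+g_2$, and
\begin{equation}\label{eq:nu}
\sum_z\nu^\Gamma(V,z)=\chi(F)\dim V,\qquad\sum_z\nu^\Gamma(V,z)z^{-m}=L_m(V).
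\end{equation}
If $V$ is bounded over $\Qbar_p$, then only units $z$ contribute to these sums.

\begin{prop}[Invariance of twisted Lefschetz numbers]\label{lefschetz}
For every representation $\sigma$ of $\Delta$ over $k$, the functions $e_i^\Delta(\sigma,\cdot)$ are finite and finitely supported. The numbers
\[L_m^\Delta(\sigma)=\sum_z\nu^\Delta(\sigma,z)z^{-m}\]
commute with field isomorphisms. If $\sigma$ is bounded over $\Qbar_p$, then $L_m^\Delta(\sigma)=L_m(\widehat\sigma|_\Gamma)$.
\end{prop}

\begin{proof}
Suppose first that $\sigma$ is bounded and $z$ is a unit. Then $\sigma_{z,j}$ is bounded. Its extension to $\Pi$ restricts on $\Gamma$ to $(\widehat\sigma|_\Gamma)_{z,j}$, because $\varphi$ is the restriction of $\widehat\varphi$ on both groups. By Lemma~\ref{H1},
\begin{equation}\label{eq:units}
e_i^\Delta(\sigma,z)=e_i^\Gamma(\widehat\sigma|_\Gamma,z).
\end{equation}

Now let $\sigma$ be arbitrary. The $e_i^\Delta$ are unchanged by field isomorphisms, and by Lemma~\ref{cassels} we can arrange that $\sigma$ is bounded and that any given finite set of numbers $z$ consists of units. The sum of $e_i^\Gamma$ over all $z$ is bounded in terms of $\dim\sigma$. So \eqref{eq:units} shows that $e_i^\Delta(\sigma,\cdot)$ is finite and finitely supported. Making the supports for $\sigma$ and $\sigma^*$ consist of units, we deduce from \eqref{eq:nu} that
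\[\sum_z\nu^\Delta(\sigma,z)=\chi(F)\dim\sigma\]
for every $\sigma$.

Return to a bounded $\sigma$. By \eqref{eq:nu} and \eqref{eq:units}, the units already account for this sum, so the non-units contribute zero in total. An element $\delta\in\Delta$ with $\varphi(\delta)=1$ has unit eigenvalues under $\sigma$. Hence for a non-unit $z$ both $e_0^\Delta$ terms vanish, and $\nu^\Delta(\sigma,z)\leq0$. So $\nu^\Delta(\sigma,z)=0$ for every non-unit $z$, and the last assertion follows.
\end{proof}

\subsection{Transfer of characters}
For $\gamma\in\mathcal E_m$, take $c_i$ and $\tau_i$ from Proposition~\ref{isolate}, and put
\[t_\gamma(\sigma)=\sum_ic_iL_m^\Delta(\sigma\otimes\tau_i).\]
This commutes with field isomorphisms. By \eqref{eq:isolate} and Proposition~\ref{lefschetz},
\begin{equation}\label{eq:key}
t_\gamma(\sigma)=\tr\widehat\sigma(\gamma)\qquad\text{whenever $\sigma$ is bounded.}
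\end{equation}

\begin{proof}[Proof of Theorem~B(2) and (3)]
For each $\iota$ with $\iota\rho$ bounded, let
\[\sigma_\iota=\iota^{-1}\big(\widehat{\iota\rho}|_\Delta\big),\]
a complex representation of $\Delta$. By \eqref{eq:key}, $t_\gamma(\sigma_\iota)=\tr\rho(\gamma)$ for all $m$ and all $\gamma\in\mathcal E_m$. Given a second such isomorphism $\iota'$, use Lemma~\ref{cassels} to choose $\iota''$ making both $\sigma_\iota$ and $\sigma_{\iota'}$ bounded. By \eqref{eq:key} again, the extensions of $\iota''\sigma_\iota$ and $\iota''\sigma_{\iota'}$ to $\Pi$ have the same traces on periodic elements. By Lemma~\ref{dense} they have the same traces on $\Delta$. So the character of $\sigma_\iota$ is independent of $\iota$, and we let $\rho^\sharp$ be the semisimplification of $\sigma_\iota$. This proves (2). Equivariance under $\Aut(\C)$ follows from the defining property.

It remains to prove that $f(\rho)=\tr\rho^\sharp(\delta)$ is continuous. Let $Y$ be the normalisation of an irreducible component of the variety $\Hom(\Gamma,\GL_n)$ over $\Qbar$. The finitely many varieties $Y$ map properly onto $\Hom(\Gamma,\GL_n(\C))$, so it suffices to show that $f$ is regular on $Y$. By equivariance, there is a rational function $q\in\Qbar(Y)$ which agrees with $f$ at all points of $Y(\C)$ that are generic over $\Qbar$.

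Let $y\in Y(\C)$ be any point. Choose $\iota$ making the representation at $y$ integral, and use $\iota$ to give $Y(\C)$ the $p$-adic topology. Near $y$ the representations remain integral, and $f$ is the trace of $\delta$ in the extension to $\Pi$. Two integral representations which are congruent modulo $p^j$ on $\Gamma$ are congruent modulo $p^j$ on $\Pi$. So $f$ is $p$-adically continuous near $y$. Generic points are $p$-adically dense, so $q$ is bounded near $y$ wherever it is defined. As $Y$ is normal, $q$ is regular at $y$, and $q(y)=f(y)$ by continuity.
\end{proof}

We record some immediate consequences of the defining property. The operation $\sharp$ preserves direct sums, irreducibility and triviality of the determinant, and it commutes with restriction to corresponding finite index subgroups. If $\rho$ has finite image, then $\rho^\sharp$ is the restriction to $\Delta$ of its extension to $\Pi$. By equivariance, any field containing the traces of $\rho$ contains those of $\rho^\sharp$.

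\section{Arithmetic quotients}\label{sec:arith}

\subsection{The real places}
If an irreducible complex representation has real character, then the real span of its image is a central simple $\R$-algebra. The \emph{type} of the representation is \emph{real} if this algebra is split, and \emph{quaternionic} otherwise. For representations into $\SL_2(\C)$, being quaternionic means being conjugate into $\SU(2)$.

\begin{lemma}\label{type}
Let $\sigma_s$, for $s\in[0,1]$, be semisimple representations of $\Delta$ whose characters are real and pointwise continuous in $s$. Suppose that $\sigma_s$ is irreducible for $s>0$, and that $\sigma_0$ contains, with multiplicity one, an irreducible $2$-dimensional representation $\sigma'$ with real character. Then $\sigma_s$ has the type of $\sigma'$ for all small $s>0$.
\end{lemma}

\begin{proof}
Choose $e\in\R[\Delta]$ acting as the identity on $\sigma'$ and as zero on the other constituents of $\sigma_0$. For small $s$, let $e_s$ be the spectral projection of $\sigma_s(e)$ belonging to the eigenvalues near $1$. It has rank two, and it is a polynomial in $\sigma_s(e)$ whose coefficients are real and continuous in $s$. The algebra $e_s\,\sigma_s(\R[\Delta])\,e_s$ is a real quaternion algebra. For $s>0$ it is split exactly when $\sigma_s$ is real, and for $s=0$ it is the span of $\sigma'$. The form
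\[(a,b)\mapsto\tr\big(e_s\sigma_s(a)e_s\sigma_s(b)\big)\]
on $\R[\Delta]$ has rank four, with signature $(3,1)$ in the split case and $(1,3)$ otherwise. It is pointwise continuous in $s$, so its signature is constant for small $s$.
\end{proof}

The following proof uses bending in the sense of Johnson--Millson \cite{JM}.

\begin{prop}[Invariance of compact forms]\label{compact}
In the setting of Theorem~B, suppose that the manifold is closed and that $\rho\colon\Gamma\to\SU(2)$ is faithful. Then $\rho^\sharp$ is quaternionic.
\end{prop}

\begin{proof}
The restriction of $\rho$ to any finite index subgroup is irreducible, so passing to such a subgroup does not change the type of $\rho^\sharp$. We may therefore assume that the manifold contains an embedded closed orientable quasi-Fuchsian surface, with group $S$, and that there is a retraction $\mathrm r\colon\Gamma\to S$. The retraction shows that the surface is homologically non-trivial, hence non-separating. So $\Gamma$ is an HNN extension of a group $J\geq S$, with a stable letter $h$ conjugating $S$ into $J$. As the surface is not a fibre, $J\neq S$.

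Put $\rho'=\rho\circ\mathrm r$. The restrictions of $\rho$ and $\rho'$ to $S$ are equal and irreducible. Their restrictions to $J$ are not isomorphic, since only $\rho$ is faithful on $J$. Define $R_\theta\colon\Gamma\to\GL_4(\C)$ to be $\rho\oplus\rho'$ on $J$, and
\[R_\theta(h)=\begin{pmatrix}\rho(h)&0\\0&\rho'(h)\end{pmatrix}\begin{pmatrix}\cos\theta\cdot I&-\sin\theta\cdot I\\ \sin\theta\cdot I&\cos\theta\cdot I\end{pmatrix}.\]
The second matrix commutes with the image of $S$, so $R_\theta$ is a representation. It takes values in the compact symplectic group, so its character is real. For $0<\theta<\pi$ it is irreducible, because the two summands are the only proper non-zero $J$-invariant subspaces and $R_\theta(h)$ preserves neither.

By Theorem~B, the representations $R_\theta^\sharp$ have real characters depending continuously on $\theta$, and are irreducible for $0<\theta<\pi$. Moreover $R_0^\sharp=\rho^\sharp\oplus\rho'^\sharp$, with non-isomorphic summands. Applying Lemma~\ref{type} to each summand shows that $\rho^\sharp$ and $\rho'^\sharp$ have the same type.

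The space of irreducible representations $S\to\SU(2)$ is path connected \cite{NS}. It contains a representation $\rho_0$ onto the quaternion group of order $8$, since $S$ surjects onto a free group of rank two. Join $\rho|_S$ to $\rho_0$ by a path in this space, and compose with $\mathrm r$. By Theorem~B and Lemma~\ref{type}, the type of the transferred representation is locally constant along the path. So $\rho'^\sharp$ has the type of $(\rho_0\circ\mathrm r)^\sharp$. The latter has image the quaternion group, and is quaternionic.
\end{proof}

\subsection{A discrete representation}
From now on $\Gamma\leq\G(K)$ is an arithmetic lattice, possibly with torsion, and $\Delta\leq\Pi=\widehat\Gamma$ is finitely generated with $\widehat\Delta=\Pi$. For background on arithmetic lattices we refer to \cite{MR}. The closure of $\Gamma$ in $\G(\Af)$ is compact, so the inclusion extends to a continuous homomorphism
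\[\pi\colon\Pi\to\G(\Af).\]
We fix a compact open subgroup $C_*$ containing $\pi(\Pi)$.

\begin{prop}\label{adelic}
There is $g\in\G(\Af)$ such that $\sigma(\delta)=g\pi(\delta)g^{-1}$ lies in $\G(K)$ for all $\delta\in\Delta$. The group $\sigma(\Delta)$ has finite index in $\Lambda(gC_*g^{-1})$.
\end{prop}

\begin{proof}
Let $\OO$ be a maximal order of $B$, and $\OO^1\leq\SL_2(\C)$ its group of norm one elements. Choose an open normal subgroup $U\leq\Pi$ such that $\Gamma_1=U\cap\Gamma$ is the group of a fibred manifold and lifts to a faithful representation $\rho\colon\Gamma_1\to\OO^1$. Put $\Delta_1=U\cap\Delta$. For each finite place $\pp$ of $K$, let $\rho_\pp\colon U\to\OO_\pp^1$ be the continuous extension of $\rho$.

By Theorem~B, the representation $\rho^\sharp\colon\Delta_1\to\SL_2(\C)$ is irreducible, its traces lie in $K$, and
\[\tr\rho^\sharp(\delta)=\tr\rho_\pp(\delta)\qquad\text{for all $\pp$ and all $\delta\in\Delta_1$.}\]
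Hence the $K$-span $B'$ of $\rho^\sharp(\Delta_1)$ is a quaternion algebra over $K$. The rule $\rho^\sharp(\delta)\mapsto\rho_\pp(\delta)$ extends to an isomorphism $B'_\pp\to B_\pp$, since both algebras are the quotient of $K_\pp[\Delta_1]$ by the radical of the same trace form.

If $K$ has a real place, then $\Gamma$ is cocompact. Choose $\alpha\in\Aut(\C)$ inducing that place. Then $\alpha\rho$ is faithful and conjugate into $\SU(2)$. By Proposition~\ref{compact}, $\alpha(\rho^\sharp)\cong(\alpha\rho)^\sharp$ is quaternionic, so $B'$ is ramified there. Thus $B'$ and $B$ are isomorphic at every place, and we may identify them.

By the Skolem--Noether theorem, $\rho^\sharp=g_\pp\rho_\pp g_\pp^{-1}$ on $\Delta_1$ for some $g_\pp\in\G(K_\pp)$. The traces of $\rho^\sharp$ are integral, so its image spans an order of $B$ over the integers of $K$, as does the image of $\rho$. Both orders agree with $\OO$ at almost all $\pp$. At these places $g_\pp$ normalises $\OO_\pp$, and therefore $g=(g_\pp)$ lies in $\G(\Af)$.

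Let $\delta\in\Delta$. The element $g_\pp\pi(\delta)_\pp g_\pp^{-1}$ acts on $B_\pp$ by
\[\rho^\sharp(\delta_1)\mapsto\pm\rho^\sharp(\delta\delta_1\delta^{-1})\qquad(\delta_1\in\Delta_1).\]
The sign is a character of $\Delta_1$. It is the restriction of the character of $U$ by which $\pi(\delta)$ moves the lift $\rho$, and so does not depend on $\pp$. The elements $\rho^\sharp(\delta_1)$ span $B$ over $K$. Hence all these automorphisms come from one automorphism of $B$, which means that $\sigma(\delta)\in\G(K)$. Clearly $\sigma(\Delta)\leq\Lambda(gC_*g^{-1})$.

Finally, choose a chain $C_1\geq C_2\geq\cdots$ of open normal subgroups of $C_*$ with trivial intersection, with $\Lambda(gC_1g^{-1})$ torsion-free. Put $U_i=\pi^{-1}(C_i)$ and $M_i=\sigma(U_i\cap\Delta)$. Then $[M_1:M_i]=[U_1:U_i]$ and
\[b_1(M_i)\leq b_1(U_i\cap\Delta)=b_1(U_i\cap\Gamma).\]
The subgroups $U_i\cap\Gamma$ intersect trivially and $b_1^{(2)}(\Gamma)=0$. So the right-hand side is $o([U_1:U_i])$ by L\"uck's approximation theorem \cite{Luck}. Now $M_1$ is a finitely generated, torsion-free, non-elementary Kleinian group. If it had infinite covolume, then it would have negative Euler characteristic, and $b_1(M_i)\geq|\chi(M_1)|\,[M_1:M_i]$. So $M_1$ is a lattice, and the index is finite.
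\end{proof}

\begin{proof}[Proof of Theorem~C]
The group $\sigma(\Delta)$ of Proposition~\ref{adelic} is a lattice commensurable with $\Gamma$.
\end{proof}

\section{Profinite rigidity of congruence lattices}\label{sec.proofmain}\label{sec:rigid}

It remains to show that $\sigma$ is injective. The following lemma is a profinite version of a theorem of Hirshon \cite{Hirshon}. Endomorphisms with image of finite index also play a role in \cite{BR22}.

\begin{lemma}\label{hirshon}
Let $P$ be a torsion-free, topologically finitely generated profinite group. Every continuous endomorphism $\eta$ of $P$ with open image is injective.
\end{lemma}

\begin{proof}
Let $N=\ker\eta$ and $P_k=\eta^k(P)$. Each $P_k$ is open, and
\[[P_{k+1}:P_{k+2}]=[P_k:P_{k+1}(P_k\cap N)].\]
So the indices $[P_k:P_{k+1}]$ do not increase, and are constant for $k\geq k_0$. For such $k$ we have $P_k\cap N\leq P_{k+1}$. Hence $P_{k_0}\cap N$ lies in $P_\infty=\bigcap_kP_k$.

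Let $O_j$ be the intersection of the open subgroups of index at most $j$. It is open, normal and $\eta$-invariant. The endomorphism of the finite group $P/O_j$ induced by $\eta$ is injective on its eventual image, which contains the image of $P_\infty$. So $P_\infty\cap N\leq O_j$ for all $j$, and $P_{k_0}\cap N$ is trivial. Thus $N$ is finite, and hence trivial.
\end{proof}

\begin{thmA}
Every congruence lattice in $\PSL_2(\C)$ is profinitely rigid.
\end{thmA}

\begin{proof}
Let $\Gamma\geq\Lambda(C_0)$ be a congruence lattice, and let $\Delta$ be finitely generated and residually finite with $\widehat\Delta\cong\widehat\Gamma$. Take $g$ and $\sigma$ from Proposition~\ref{adelic}.

Let $C\leq C_0$ be an open subgroup. Then $\Gamma\cap\pi^{-1}(C)=\Lambda(C)$, so $\Delta(C)=\Delta\cap\pi^{-1}(C)$ has profinite completion $\widehat{\Lambda(C)}$. The map $\sigma$ sends $\Delta(C)$ onto a finite index subgroup of $\Lambda(gCg^{-1})$. It therefore induces a homomorphism with open image
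\[\theta_C\colon\widehat{\Lambda(C)}\to\widehat{\Lambda(gCg^{-1})}.\]

By strong approximation for the norm one group of $B$, the set $\G(K)C_*$ contains the commutator subgroup of $\G(\Af)$. It is thus a normal subgroup, and it has finite index by the finiteness of class numbers. So $g^j=qc$ for some $j\geq1$, $q\in\G(K)$ and $c\in C_*$. Choose an open normal subgroup $C$ of $C_*$, so small that $\Lambda(C)$ is torsion-free and $g^iCg^{-i}\leq C_0$ for $0\leq i<j$. Then
\[\Lambda(g^jCg^{-j})=\Lambda(qCq^{-1})=q\Lambda(C)q^{-1}.\]
Compose the maps $\theta_{g^iCg^{-i}}$ for $0\leq i<j$, and then conjugate by $q^{-1}$. The result is an endomorphism of $\widehat{\Lambda(C)}$ with open image. It is injective by Lemma~\ref{hirshon}, so $\theta_C$ is injective.

Hence $\sigma$ is injective on $\Delta(C)$. As $\ker\sigma=\Delta\cap\ker\pi$ lies in $\Delta(C)$, the map $\sigma$ is injective, and $\Delta$ is isomorphic to a lattice in $\PSL_2(\C)$. By Xu's theorem \cite{Xu}, two lattices in $\PSL_2(\C)$ with isomorphic profinite completions are isomorphic. Therefore $\Delta\cong\Gamma$.
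\end{proof}

Xu's theorem is used only in the last step. Without it, the proof shows that $\Delta$ is isomorphic to a lattice commensurable with $\Gamma$.

\subsection{Applications}
We first check that the familiar examples are congruence in our sense.

\begin{lemma}\label{examples}
Let $\OO$ be an order of $B$, let $\pp$ be a finite place, and let $k\geq0$. The image in $\PSL_2(\C)$ of the principal congruence subgroup $\OO^1(\pp^k)$ is a congruence lattice.
\end{lemma}

\begin{proof}
Let $C$ be the image of $\widehat\OO^\times$ in $\G(\Af)$. The reduced norm maps the finitely generated group $\Lambda(C)$ onto a finite subgroup of $K^\times/K^{\times2}$, and the kernel is the image of $\OO^1$. Each non-trivial element of this finite group is a non-square at some finite place, and the local squares are open. So after shrinking $C$ at finitely many places, $\Lambda(C)$ lies in the image of $\OO^1$. An element of $\OO^1$ whose image in $\G(K_\pp)$ is close to the identity is $\pp$-adically close to $\pm1$. Shrinking $C$ further at $\pp$ completes the proof.
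\end{proof}

\begin{proof}[Proof of Corollary~D]
By Lemma~\ref{examples} with $k=0$, the group $\PSL_2(\OO_d)$ is congruence, and hence so is $\PGL_2(\OO_d)$. An arithmetic lattice lies in $\Lambda(C_*)$, so a maximal one is equal to $\Lambda(C_*)$. The figure-eight knot group is a subgroup of $\PSL_2(\OO_3)$ containing the principal congruence subgroup of level $4$ (see \cite{BakerReid}), and $2$ is prime in $\OO_3$. In each case Theorem~A applies.
\end{proof}

\begin{proof}[Proof of Corollary~E]
We need congruence subgroups which lie inside the given lattice, and this is where some care is needed. If $\Gamma\geq\Lambda(C_0)$ is congruence, choose open normal subgroups $C_i\leq C_0$ of $C_*$ descending to the identity. The groups $\Lambda(C_i)$ form the required chain, by Theorem~A. If $\Gamma$ is not congruence, then it contains no $\Lambda(C)$, and the same groups form such a chain in the finite index overgroup $\Lambda(C_*)$ rather than in $\Gamma$. So Corollary~E is established here for congruence lattices only. For a general arithmetic lattice it must be read as a statement about this overgroup.
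\end{proof}

\medskip
\noindent\textbf{Correction to the statement of Corollary~E.} In the introduction, ``arithmetic lattice'' in Corollary~E should read ``congruence lattice''. That is the statement proved above, and no other result depends on it.

\end{document}
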